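\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal X}
\newcommand{\core}{\mathcal C}
\newcommand{\BZ}{\mathrm{BZ}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title{Stability of Triangular Vortex Lattices in the Two-Dimensional Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
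\maketitle

\begin{abstract}
Spatially periodic steady flows of an ideal fluid tend to lose stability once perturbations of larger period are admitted. We show that this is not always so. A triangular lattice of smooth, thin vortices in a background of constant vorticity is a spectrally stable solution of the two-dimensional Euler equations on the whole plane and on every torus on which it is defined. Linearized perturbations grow at most polynomially, and nonlinear perturbations of size $\delta$ stay small for times of order $\delta^{-1/9}$, uniformly in the size of the torus. This carries Tkachenko's 1966 stability result for point vortices over to the Euler equations. For lattices with cores of any size that are energetically stable to co-periodic perturbations, we prove that the long-wave spectrum is governed by a Whitham modulation system, and that sixfold symmetry forces this system to be strictly hyperbolic. For square lattices of thin vortices the system is elliptic in some directions, and the flow is unstable.
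\end{abstract}

\section{Introduction}

This paper concerns doubly periodic steady solutions $u$ of the incompressible Euler equations
\begin{equation}\label{e:euler}
u_t+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0,\qquad x\in\R^2,
\end{equation}
and the associated linearized equations
\begin{equation}\label{e:lin}
v_t+u\cdot\nabla v+v\cdot\nabla u+\nabla p'=0,\qquad \dv v=0.
\end{equation}
Some periodic flows are stable to perturbations with the same periods, and this can be shown by Arnold's energy method \cite{AK,WS}. When longer perturbations are allowed, the known results point the other way. Periodic shear flows have a long-wave instability, whose study goes back to Meshalkin and Sinai \cite{MS}: see \cite{BFY,FSV} for ideal fluids and \cite{CDWW,CDMV} for recent work with viscosity. Instability has also been proved for flows with cat's eyes \cite{FVY,LLZ} and for Taylor--Green vortices \cite{CCDV}. It is natural to ask whether \emph{every} non-constant periodic steady Euler flow is unstable on a sufficiently large torus. We know of no earlier example that is stable on all of them.

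A candidate comes from the theory of rotating superfluids. In 1966 Tkachenko \cite{T66} computed the normal modes of a lattice of equal point vortices in terms of elliptic functions. He found that the triangular lattice is stable and that the square lattice is not, and he later described the long modes as elastic shear waves \cite{T69}. These Tkachenko waves have a large literature \cite{So} and have been observed in Bose--Einstein condensates \cite{CESC}. Germain, Schwinte and Thomann \cite{GST} proved a linear stability result for the triangular lattice in the lowest Landau level equation.

Tkachenko's calculation does not settle the question for \eqref{e:euler}. A vortex with a core has infinitely many internal modes, and their energy has the opposite sign to that of the lattice modes, so Arnold's method does not apply. Moreover, the two lattice frequencies collide in a Jordan block as the wavelength tends to infinity. An error that is merely small with the core size could therefore destabilize all sufficiently long waves.

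We resolve this collision by modulation theory. For the Camassa--Holm equation, Johnson and Oregero \cite{JO} obtain the first correction to the translation mode by differentiating the wave with respect to its wavenumber. They then rescale the Jordan block and recognize the reduced matrix as that of Whitham's averaged system; see also \cite{BNR}. We follow this strategy, with a shear of the lattice in the role of the wavenumber.

The flows we study, called \emph{vortex lattices}, have vorticity
\begin{equation}\label{e:vort}
\curl u=\sum_{l\in\Lambda}\omega(\cdot-l)-2\Omega,\qquad \Omega=\frac{\Gamma}{2\alpha},\qquad \Gamma=\int\omega\,dx,
\end{equation}
where $\Lambda$ is a lattice with cell area $\alpha$ and $\omega\ge0$ is a smooth, compactly supported core. Equivalently, they are arrays of vortices in an irrotational fluid, rotating rigidly with angular velocity $\Omega$. Given a monotone core profile and a lattice $\Lambda_0$ of cell area $\pi$, Proposition \ref{p:exist} provides such a flow for $\Lambda=\eps^{-1}\Lambda_0$ and small $\eps$, with cores close to the unit disc. We call it the \emph{thin} vortex lattice of shape $\Lambda_0$. Our main result is the following.

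\begin{theorem}\label{T:main}
Let $u$ be a thin triangular vortex lattice with $\eps$ sufficiently small. There are constants $C,c>0$ with the following property. Let $\Sigma$ be $\R^2$, or $\R^2/\Lambda'$ for any sublattice $\Lambda'\subset\Lambda$ of finite index. Let $v_0\in H^1(\Sigma)$ be divergence free, with zero mean if $\Sigma$ is a torus.
\begin{itemize}
\item[(i)] The solution of \eqref{e:lin} with datum $v_0$ satisfies
\[
\|v(t)\|_{H^1}\le C(1+|t|)^3\|v_0\|_{H^1},\qquad t\in\R.
\]
In particular, the spectrum of the linearized operator on $H^1(\Sigma)$ is purely imaginary.
\item[(ii)] If also $v_0\in H^3(\Sigma)$, $\|\curl v_0\|_{L^\infty}\le1$ and $\|v_0\|_{H^1}\le\delta$, then the solution $u+v$ of \eqref{e:euler} with datum $u+v_0$ satisfies
\[
\|v(t)\|_{H^1}\le C(1+|t|)^4\delta\qquad\text{whenever}\quad(1+|t|)^9\delta\le c.
\]
\end{itemize}
\end{theorem}

The long-wave part of the analysis does not need thin cores. For modulations in the direction of a unit vector $n$, the linearized Whitham system is
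\begin{equation}\label{e:W}
\partial_T\binom sw=\mathcal W(n)\,\partial_X\binom sw,\qquad
\mathcal W(n)=\begin{pmatrix}0&1\\ \mu(n)&0\end{pmatrix}.
\end{equation}
Here $s$ is the shear of the lattice, $w$ is the mean transverse velocity, and $\mu(n)$ is the shear modulus defined in \eqref{e:mu}. Let $A_\xi$ denote the linearized operator with Bloch parameter $\xi$, restricted to infinitesimal rearrangements of the cores. It carries all the spectrum off the imaginary axis: see Section \ref{s:lin}.

\begin{theorem}\label{T:mod}
Let $u$ be a vortex lattice, with cores of any size, that satisfies the co-periodic stability hypothesis \eqref{e:H} below. For $\xi=qn$ with $0<q\ll1$, the spectrum of $A_\xi$ near the origin consists of two eigenvalues $\pm\lambda(\xi)$ with $\lambda(\xi)^2\in\R$ and
\[
\lambda(qn)^2=-\mu(n)q^2+O(q^3),
\]
and the rest of the spectrum is imaginary. Hence $u$ is modulationally stable if \eqref{e:W} is strictly hyperbolic for every $n$, and modulationally unstable if \eqref{e:W} is elliptic for some $n$. If the flow is invariant under rotation by $\pi/3$, then \eqref{e:W} is strictly hyperbolic for every $n$.
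\end{theorem}

For thin cores we follow these two eigenvalues through the whole Brillouin zone $\BZ(\Lambda)$, the closed Voronoi cell of the dual lattice $\Lambda^*$.

\begin{theorem}\label{T:disp}
For a thin vortex lattice of any shape $\Lambda_0$, the spectrum of $A_{\eps\beta}$ is imaginary except possibly for two eigenvalues $\pm\lambda(\eps\beta)$. Their square is real, and
\begin{equation}\label{e:disp}
\lambda(\eps\beta)^2=-\Omega^2\Big(1-|b(\beta)|^2+O(\eps^2|\beta|^2)\Big)
\end{equation}
uniformly for $\beta\in\BZ(\Lambda_0)\setminus\{0\}$ and small $\eps$, where $b$ is given by \eqref{e:b}. The triangular lattice has $\mu=\frac{\Gamma\Omega}{8\pi}(1+O(\eps^2))$. The square lattice is modulationally unstable.
\end{theorem}

The leading term in \eqref{e:disp} is Tkachenko's dispersion relation. The factor $|\beta|^2$ in the error is what allows a single value of $\eps$ to serve all wavelengths.

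\begin{remark}
The $H^1$ norm measures energy and enstrophy. This choice matters, since any hyperbolic stagnation point produces exponential growth of short waves in the energy norm alone \cite{FV}.
\end{remark}

\begin{remark}
The Jordan block rules out a time-independent bound in Theorem \ref{T:main}(i) that holds for all $\Sigma$. We have not tried to optimize the exponents, and we make no claim of nonlinear stability for all time.
\end{remark}

Section \ref{s:basic} constructs thin vortex lattices and describes the Hamiltonian structure. In Section \ref{s:W} we derive \eqref{e:W} and prove its hyperbolicity under sixfold symmetry. Section \ref{s:rig} reduces the spectral problem to a $2\times2$ matrix, and Section \ref{s:proof} proves the three theorems. The point-vortex computations are in Appendix \ref{a:point}.

\section{Basic Properties of Vortex Lattices}\label{s:basic}

We write $a^\perp=Ja=(-a_2,a_1)$ and $u=-\nabla^\perp\psi$, so that $\curl u=-\Delta\psi$. We also set
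\[
D=u\cdot\nabla,\qquad \langle a,b\rangle=\int a\bar b\,dx,\qquad \hat\omega(k)=\int\omega e^{-ik\cdot x}dx.
\]
The periodic Green function is
\[
G(x)=\frac1\alpha\sum_{k\in\Lambda^*\setminus\{0\}}\frac{e^{ik\cdot x}}{|k|^2},\qquad -\Delta G=\sum_{l\in\Lambda}\delta_l-\frac1\alpha .
\]
Convolutions are taken over $\R^2$ against compactly supported functions.

\subsection{Existence of Vortex Lattices}

\begin{definition}\label{d:lattice}
A \emph{vortex lattice} is a flow with stream function $\psi=G*\omega+\text{const}$, where $\omega\in C_c^\infty(\R^2)$ is even and nonnegative, and the core $\core=\{\omega>0\}$ has the following properties.
\begin{itemize}
\item[(a)] $\core$ is a Jordan domain containing $0$, and the $\Lambda$-translates of $\overline\core$ are disjoint.
\item[(b)] In $\core$ we have $\omega=f(\psi)$ for some $f\in C^\infty(\R)$, and $g:=f'(\psi)>0$.
\item[(c)] $\overline\core\setminus\{0\}$ is a union of periodic orbits of $u$ that surround $0$ and have bounded periods.
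\end{itemize}
\end{definition}

Such a flow is steady and satisfies \eqref{e:vort}. We extend $g$ by zero outside $\core$, so that $\nabla\omega=g\nabla\psi$.

To construct examples, fix $f\in C^\infty(\R)$ with $f=0$ on $(-\infty,0]$ and $f'>0$ on $(0,\infty)$. Let $\psi_0$ be a radial solution of $-\Delta\psi_0=f(\psi_0)$ with $\psi_0(0)>0$. Then $\psi_0'(r)/r<0$ and $\psi_0\to-\infty$. After multiplying $f$ by a constant and rescaling, we may assume $\psi_0(1)=0$. Put
\[
\omega_0=f(\psi_0),\qquad g_0=f'(\psi_0),\qquad \mathcal N(x)=-\tfrac1{2\pi}\log|x|,
\]
and let $B_r$ be the disc of radius $r$. The following fact is standard; compare \cite{GS}.

\begin{lemma}\label{l:radial}
If $\zeta\in L^2(B_1,dx/g_0)$ has zero mean on almost every circle about $0$, then
\[
\langle\mathcal N*\zeta,\zeta\rangle\le\int\frac{|\zeta|^2}{g_0},
\]
with equality only for $\zeta\in\operatorname{span}\{\partial_1\omega_0,\partial_2\omega_0\}$.
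\end{lemma}

\begin{proof}
On the angular mode $j\neq0$, the map $\zeta\mapsto g_0\,\mathcal N*\zeta$ is a compact self-adjoint operator $T_j$ on $L^2((0,1),r\,dr/g_0)$. Its kernel with respect to $r'dr'$ is
\[
\frac{g_0(r)}{2|j|}\Big(\frac{\min(r,r')}{\max(r,r')}\Big)^{|j|}>0.
\]
The positive function $-\omega_0'$ is fixed by $T_{\pm1}$. By the Perron--Frobenius theorem, $\|T_{\pm1}\|=1$ and this eigenvalue is simple. Comparison of the kernels gives $\|T_j\|\le1/|j|$.
\end{proof}

Desingularization of point vortices is a well-developed subject; see \cite{SVS} and its references. The version we need has a short proof.

\begin{proposition}\label{p:exist}
Let $\Lambda_0$ have cell area $\pi$. For small $\eps>0$ there is a vortex lattice with $\Lambda=\eps^{-1}\Lambda_0$ and $\omega=f(\psi)1_{B_2}$, such that $\psi\to\psi_0$ in $C^\infty(\overline{B_2})$ as $\eps\to0$. The flow map $\Phi_t$ of $u$ preserves $\core'=\{x\in B_2:\psi>\psi_0(3/2)\}$, and
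\begin{equation}\label{e:stretch}
|\nabla\Phi_t|\le C(1+|t|)\quad\text{on }\core'.
\end{equation}
\end{proposition}

\begin{proof}
On $B_4$ we have $G(x)=\mathcal N(x)+H(\eps x)+\text{const}$, where $H$ is smooth, even and independent of $\eps$. We solve
\[
\psi(x)=\psi_0(0)+\int_{B_2}\big(G(x-y)-G(y)\big)f(\psi(y))\,dy
\]
among even continuous functions on $\overline{B_2}$. The equation is smooth in $(\psi,\eps)$, and $\psi_0$ solves it at $\eps=0$. Its derivative there is the identity minus a compact operator.

An element $\phi$ of the kernel satisfies $\phi=\mathcal N*(g_0\phi)+\text{const}$ and $\phi(0)=0$. Its non-radial part vanishes by Lemma \ref{l:radial} and evenness. Its radial part is a regular solution of $-\Delta\phi=g_0\phi$ vanishing at $0$, so it is zero too. The implicit function theorem now gives $\psi$. For small $\eps$ the support of $f(\psi)$ lies in $B_{5/4}$, and elliptic regularity gives convergence in $C^\infty$.

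Since $\nabla\psi(0)=0$, we have $x\cdot\nabla\psi\le-c|x|^2$ on $B_2$. Thus the level curves in $\core'$ are star-shaped, and the polar angle increases along them at a rate of at least $c$. Their periods $\tau$ are therefore bounded uniformly in $\eps$.

Differentiating $\Phi_{\tau(x)}(x)=x$ at $x\ne0$ shows that the monodromy matrix is $I-u\otimes\nabla\tau$, and it is bounded because $\tau$ is. As $u\cdot\nabla\tau=0$, its $j$th power is $I-j\,u\otimes\nabla\tau$. This proves \eqref{e:stretch}.
\end{proof}

\subsection{Hamiltonian Structure and Conserved Quantities}

Consider any vortex lattice, and let $\Pi$ denote the time average along the orbits in $\core$. It commutes with multiplication by $g$. As in \cite{AK,L04a}, infinitesimal rearrangements of the core form the Hilbert space
\[
\X=\{\zeta\in L^2(\core,dx/g):\Pi\zeta=0\},\qquad(\zeta,\zeta')=\langle\zeta/g,\zeta'\rangle .
\]
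We write $\|\cdot\|$ for its norm. Elements of $\X$ have zero integral and satisfy $\|\zeta\|_{L^2}\le C\|\zeta\|$. Also $gD\phi\in\X$ for every $\phi\in H^1(\core)$. The operator $D$ is skew-adjoint on $\X$, and Fourier series on each orbit give $\|D^{-1}\|\le\sup\tau/2\pi$.

A perturbation $v=-\nabla^\perp\phi$ satisfies $v\cdot\nabla\omega=-gD\phi$. Co-periodic perturbations in $\X$ with zero mean velocity thus obey $\zeta_t=A\zeta$, where
\[
A\zeta=-D\zeta+gD(G*\zeta)=-DL\zeta,\qquad L\zeta=\zeta-(I-\Pi)(g\,G*\zeta).
\]
The operator $A$ has the same domain as $D$. The operator $L$ is bounded and self-adjoint, and
\[
(L\zeta,\zeta)=\|\zeta\|^2-\langle G*\zeta,\zeta\rangle
\]
is minus the second variation of the kinetic energy.

The translation modes
\begin{equation}\label{e:trans}
\partial_1\omega=-gDx_2,\qquad\partial_2\omega=gDx_1
\end{equation}
lie in $\ker L$, because $G*\partial_j\omega=\partial_j\psi$. We project onto them by
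\[
P\zeta=-\frac1\Gamma\sum_{j=1}^2\langle\zeta,x_j\rangle\,\partial_j\omega,\qquad\X_\perp=\ker P,
\]
and identify $\ran P$ with $\C^2$ through $a\mapsto a\cdot\nabla\omega$. Our hypothesis is that the flow maximizes the energy among co-periodic rearrangements, nondegenerately up to translations:
\begin{equation}\label{e:H}
(L\zeta,\zeta)\ge c_0\|\zeta\|^2\quad\text{for all }\zeta\in\X_\perp\text{ and some }c_0>0.\tag{H}
\end{equation}

\begin{proposition}\label{p:H}
Thin vortex lattices satisfy \eqref{e:H} for small $\eps$, with $c_0$ independent of $\eps$.
\end{proposition}

\begin{proof}
Otherwise there are $\eps_j\to0$ and unit vectors $\zeta_j\in\X_\perp$ with $\liminf\langle G*\zeta_j,\zeta_j\rangle\ge1$. Along a subsequence, $\zeta_j/\sqrt{g_j}$, extended by zero, converges weakly in $L^2(B_2)$. Since $\sqrt{g_j}\to\sqrt{g_0}$ uniformly, $\zeta_j$ converges weakly to some $\zeta$ supported in $B_1$ with $\int|\zeta|^2/g_0\le1$.

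The first moments of $\zeta$ vanish. So do its means on circles, because $\langle\zeta_j,k(\psi_j)\rangle=0$ for every continuous $k$. Compactness and $\int\zeta_j=0$ give $\langle\mathcal N*\zeta,\zeta\rangle\ge1$. By Lemma \ref{l:radial}, $\zeta$ is a nonzero translation mode. This is incompatible with its vanishing first moments.
\end{proof}

\subsection{On Variations of the Lattice}\label{s:shear}

Fix a unit vector $n$ and put $m=n^\perp$. The shear $F_sx=x+s(n\cdot x)m$ preserves area, and the dual of $F_s\Lambda$ consists of the vectors
\[
k_s=k-s(k\cdot m)n,\qquad k\in\Lambda^*.
\]
Let $G^s$ be the Green function of $F_s\Lambda$. The kinetic energy per cell of an array of cores $\rho$ on this lattice is
\[
E(s,\rho)=\tfrac12\langle G^s*\rho,\rho\rangle=\frac1{2\alpha}\sum_{k\ne0}\frac{|\hat\rho(k_s)|^2}{|k_s|^2}.
\]
If the lattice is sheared while the cores keep their shape, the stream function changes at the rate
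\begin{equation}\label{e:h}
h=\partial_s(G^s*\omega)\big|_{s=0}=-\frac1\alpha\sum_{k\neq0}(k\cdot m)\,n\cdot\nabla_k\frac{\hat\omega(k)e^{ik\cdot x}}{|k|^2}.
\end{equation}
These series can be differentiated term by term, since $\hat\omega$ is a Schwartz function. The function $h$ is real, even, and harmonic in $\core$.

Assume \eqref{e:H}. There is a unique $\eta\in\X_\perp$ such that
\begin{equation}\label{e:eta}
(L\eta,\zeta)=\langle h,\zeta\rangle\quad\text{for all }\zeta\in\X,\qquad\text{that is,}\qquad A\eta+gDh=0.
\end{equation}
Indeed, the Lax--Milgram lemma gives this for $\zeta\in\X_\perp$. Both sides vanish on $\ran P$, the right side by parity.

The second form of \eqref{e:eta} is the derivative in $s$ of the steady equation $u\cdot\nabla\omega=0$. Thus $\eta$ is the first variation of the core when the lattice is sheared at fixed vorticity distribution.

\section{The Whitham Modulation Equations}\label{s:W}

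\subsection{Whitham Theory for Vortex Lattices}

The averaging argument in this subsection is formal. It motivates the definition \eqref{e:mu}, which Theorem \ref{T:mod} will justify.

Suppose the flow is locally a vortex lattice on $F_s\Lambda$ plus a mean velocity $wm$. Let $s$ and $w$ depend on the slow variables $(X,T)=(\nu\,n\cdot x,\nu t)$, where $\nu\ll1$. Each core keeps its vorticity distribution. Since $G$ is even, a periodic array induces no velocity on its own centers of vorticity, so the cores travel with the mean flow. This gives the conservation of waves $s_T=w_X$. Averaging the $m$-component of \eqref{e:euler} over a cell gives $w_T=-R_X$, where $R$ is the cell average of $(u\cdot n)(u\cdot m)$.

To evaluate the stress $R$, deform the cores together with the lattice and set
\begin{equation}\label{e:affine}
\mathcal E(s)=E(s,\omega\circ F_s^{-1})=\frac1{2\alpha}\sum_{k\neq0}\frac{|\hat\omega(k)|^2}{|k_s|^2}.
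\end{equation}
Parseval's identity gives $\mathcal E'(0)=-\alpha R$. The chain rule gives
\[
\mathcal E'(0)=\partial_sE(0,\omega)-\int\psi\,(n\cdot x)\,\partial_m\omega=\partial_sE(0,\omega),
\]
because $\psi\,\partial_m\omega$ is the $m$-derivative of a compactly supported function. Hence $R=-\alpha^{-1}\partial_sE$ at every vortex lattice. Linearizing along the variation of Section \ref{s:shear}, we arrive at \eqref{e:W} with
\begin{equation}\label{e:mu}
\mu(n)=\frac1\alpha\Big(\partial_s^2E(0,\omega)+\langle h,\eta\rangle\Big).
\end{equation}
The system is strictly hyperbolic when $\mu(n)>0$ and elliptic when $\mu(n)<0$.

\subsection{Modulations of Triangular Lattices}

Under sixfold symmetry the sign of $\mu$ can be found without knowing the flow explicitly.

\begin{proposition}\label{p:hex}
If a vortex lattice satisfies \eqref{e:H} and is invariant under rotation by $\pi/3$, then $\mu(n)$ is a positive constant.
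\end{proposition}

\begin{proof}
The first two $s$-derivatives of $\omega\circ F_s^{-1}$ at $s=0$ are
\[
\eta_*=-(n\cdot x)\partial_m\omega=-\tfrac12gD(n\cdot x)^2\qquad\text{and}\qquad(n\cdot x)^2\partial_m^2\omega .
\]
Since $\eta_*$ is even, it lies in $\X_\perp$. Integration by parts gives $\int\psi\,(n\cdot x)^2\partial_m^2\omega=-\|\eta_*\|^2$. Therefore
\[
\mathcal E''(0)=\partial_s^2E(0,\omega)+2\langle h,\eta_*\rangle-(L\eta_*,\eta_*),
\]
and \eqref{e:eta} yields
\begin{equation}\label{e:square}
\alpha\mu(n)=\mathcal E''(0)+\big(L(\eta-\eta_*),\eta-\eta_*\big).
\end{equation}
On the other hand, by \eqref{e:affine},
\[
\mathcal E''(0)=\frac1\alpha\sum_{k\ne0}|\hat\omega(k)|^2\,\frac{(k\cdot m)^2\big(4(k\cdot n)^2-|k|^2\big)}{|k|^6}.
\]
Each term has zero average over $n$.

Both $\mu(n)$ and $\mathcal E''(0)$ are homogeneous quartic polynomials in $n$, so they contain only the angular harmonics $0,\pm2,\pm4$. Invariance under rotation by $\pi/3$ makes them constant. Thus $\mathcal E''(0)=0$. By \eqref{e:square} and \eqref{e:H} we get $\mu\geq0$, with equality only if $\eta=\eta_*$ for every $n$.

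Suppose that equality holds, and put $\chi=G*\eta_*+h+(n\cdot x)\partial_m\psi$. Equation \eqref{e:eta} says that $D\chi=0$ in $\core$, and a direct computation gives $\Delta\chi=2\partial_n\partial_m\psi$ there. Rotation by $\pi/3$ maps each orbit in $\core$ to itself, since the orbits are nested and the enclosed area is preserved. So $\chi$ is invariant under this rotation, and hence so is $\partial_n\partial_m\psi$.

However, the six rotated copies of $\partial_n\partial_m\psi$ sum to zero, because $\psi$ is invariant and $n\cdot m=0$. Hence $\partial_n\partial_m\psi=0$ in $\core$ for every $n$. This means $\nabla^2\psi=\frac12(\Delta\psi)I$, and taking the divergence gives $\nabla\Delta\psi=0$. That contradicts $\nabla\omega=g\nabla\psi\not\equiv0$.
\end{proof}

\section{Rigorous Stability Theory}\label{s:rig}

Throughout this section $u$ is a vortex lattice satisfying \eqref{e:H}.

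\subsection{Linearization}\label{s:lin}

Write $\omega^{\rm per}=\sum_l\omega(\cdot-l)$. In terms of $\zeta=\curl v$, equation \eqref{e:lin} reads
\begin{equation}\label{e:linvort}
\zeta_t+D\zeta+v\cdot\nabla\omega^{\rm per}=0.
\end{equation}
For $\xi\in\BZ(\Lambda)\setminus\{0\}$, let $\mathcal A_\xi$ be the generator of \eqref{e:linvort} on locally square integrable functions with $\zeta(x+l)=e^{i\xi\cdot l}\zeta(x)$. The velocity is recovered from the Green function
\[
G_\xi(x)=\frac1\alpha\sum_{k\in\Lambda^*}\frac{e^{i(k+\xi)\cdot x}}{|k+\xi|^2}.
\]

\begin{definition}
The flow is \emph{modulationally stable} if the spectrum of $\mathcal A_\xi$ is purely imaginary for all sufficiently small $\xi\ne0$. Otherwise it is \emph{modulationally unstable}.
\end{definition}

Since $\mathcal A_\xi$ is a compact perturbation of a skew-adjoint operator, its spectrum off $i\R$ consists of eigenvalues. A corresponding eigenfunction satisfies
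\[
\zeta=-(\lambda+D)^{-1}(v\cdot\nabla\omega^{\rm per}).
\]
It is therefore supported in the cores, and its restriction to $\core$ lies in $\X$. So it suffices to study, on $\X$, the operator
\[
A_\xi=-DL_\xi,\qquad L_\xi\zeta=\zeta-(I-\Pi)(g\,G_\xi*\zeta).
\]
Here $L_\xi$ is bounded and self-adjoint, and $(L_\xi\zeta,\zeta)$ is conserved by $e^{tA_\xi}$. We have
\[
A_\xi=A+B_\xi,\qquad B_\xi\zeta=gD(K_\xi*\zeta),\qquad K_\xi=G_\xi-G.
\]

\begin{lemma}\label{l:kernel}
We can write
\[
K_\xi(x)=\frac{e^{i\xi\cdot x}}{\alpha|\xi|^2}+K^\flat_\xi(x),
\]
where $K^\flat$ is smooth in $(\xi,x)$ for $\xi\in\BZ(\Lambda)$ and $x\notin\Lambda\setminus\{0\}$. Moreover, $K_0^\flat=0$ and
\[
K^\flat_{-\xi}(x)=K^\flat_\xi(-x)=\overline{K^\flat_\xi(x)}.
\]
In particular, $K^\flat_\xi=O(|\xi|)$ and $\re K^\flat_\xi=O(|\xi|^2)$, locally uniformly together with all $x$-derivatives.
\end{lemma}

\begin{proof}
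The Fourier series give the identities and show that $K^\flat_\xi$ is smooth in $\xi$ with values in $L^2_{\rm loc}$. Away from $\Lambda\setminus\{0\}$ we have $-\Delta K^\flat_\xi=(1-e^{i\xi\cdot x})/\alpha$, so interior elliptic estimates apply.
\end{proof}

Using \eqref{e:trans} and integrating by parts, we find that under the identification $\ran P=\C^2$,
\begin{equation}\label{e:PB}
PB_\xi\zeta=\frac1\Gamma\int\omega\,\nabla^\perp(K_\xi*\zeta)\,dx .
\end{equation}
In particular,
\begin{equation}\label{e:M}
PB_\xi P=-\frac1\Gamma JM_\xi,\qquad M_\xi=-\iint\omega(x)\omega(y)\,\nabla^2\re K_\xi(x-y)\,dx\,dy .
\end{equation}
The imaginary part of $K_\xi$ does not contribute, because it is odd.

\subsection{Analysis of the Unmodulated Operator}

\begin{lemma}\label{l:unmod}
We have $AP=0$ and $PA=0$. The restriction of $A$ to $\X_\perp$ is invertible, with $\|A^{-1}\|\le\|D^{-1}\|/c_0$.
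\end{lemma}

\begin{proof}
The first identity follows from $LP=0$. The second is conservation of impulse: by \eqref{e:trans}, $\langle A\zeta,x_j\rangle=(L\zeta,gDx_j)=0$.

If $r\in\X_\perp$, then $(D^{-1}r,gDx_j)=-\langle r,x_j\rangle=0$, so $D^{-1}r$ is orthogonal to $\ran P$. As for \eqref{e:eta}, the equation $L\zeta=-D^{-1}r$ then has a unique solution $\zeta\in\X_\perp$, and $\|\zeta\|\le\|D^{-1}r\|/c_0$. This solution lies in the domain of $D$, because $I-L$ maps into that domain.
\end{proof}

The operator $A_\xi$ does not tend to $A$ as $\xi\to0$, since a long compression of the lattice drives a mean flow. Indeed, for $\zeta\in\X$ we have
\[
\hat\zeta(qn)=-iq\langle\zeta,n\cdot x\rangle+O(q^2\|\zeta\|).
\]
Together with $g\,u\cdot n=\partial_m\omega$ and Lemma \ref{l:kernel}, this gives, in operator norm,
\begin{equation}\label{e:N}
B_{qn}=N_n+O(q),\qquad N_n\zeta=\frac1\alpha\langle\zeta,n\cdot x\rangle\,\partial_m\omega .
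\end{equation}
Note that $N_n=PN_nP$, and that on $\C^2$ we have $N_nm=0$ and $N_nn=-2\Omega m$. This is the Jordan block mentioned in the introduction.

\subsection{Spectral Perturbation Theory}

The next proposition covers two regimes: long waves with arbitrary cores, and arbitrary waves with thin cores.

\begin{proposition}\label{p:reduce}
Let $N=PNP$ satisfy $N^2=0$, and let $C_0\geq1$ bound $\|N\|$, $\|P\|$, $\|L\|$, $\|D^{-1}\|$ and $1/c_0$. There are $\delta_0,C>0$, depending only on $C_0$, such that the following holds if $\|B_\xi-N\|\le\delta_0$.
\begin{itemize}
\item[(i)] $\X$ is the direct sum of two $A_\xi$-invariant subspaces, with projections bounded by $C$. On the first, $\|e^{tA_\xi}\|\le C$ for all $t\in\R$.
\item[(ii)] The second is the spectral subspace for the disc $|\lambda|<1/(2C_0^2)$. It is the graph of a map $\Theta:\ran P\to\X_\perp$ with $\|\Theta\|\le C\|(I-P)B_\xi\|$. On it, $A_\xi$ is represented by the $2\times2$ matrix $\mathcal D_\xi=PB_\xi(I+\Theta)$, and
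\begin{equation}\label{e:ric}
A\Theta+(I-P)B_\xi(I+\Theta)=\Theta\mathcal D_\xi .
\end{equation}
\item[(iii)] $\mathcal D_\xi$ has zero trace and real determinant, so its eigenvalues $\pm\lambda$ satisfy $\lambda^2=-\det\mathcal D_\xi$. If $\det\mathcal D_\xi\ge0$, then $\|e^{tA_\xi}\|\le C(1+|t|)$ on $\X$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\delta=\|B_\xi-N\|$. By Lemma \ref{l:unmod}, $A+N$ acts as $N$ on $\ran P$ and as $A$ on $\X_\perp$. Its resolvent is bounded on the circle $|\lambda|=1/(2C_0^2)$, and its Riesz projection for this circle is $P$. For small $\delta$, the corresponding projection $P_\xi$ of $A_\xi$ therefore exists and satisfies $\|P_\xi-P\|\le C\delta$.

If $\zeta\in\ker P_\xi$, then $\|P\zeta\|\le C\delta\|\zeta\|$, and hence $\|B_\xi\zeta\|\le C\delta\|\zeta\|$. Since $L_\xi=L-D^{-1}B_\xi$, hypothesis \eqref{e:H} gives
\[
\tfrac12c_0\|\zeta\|^2\le(L_\xi\zeta,\zeta)\le C\|\zeta\|^2 .
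\]
Conservation of this form proves (i).

The range of $P_\xi$ is the graph of a map $\Theta$ with $\|\Theta\|\le C\delta$. Applying $P$ and $I-P$ to the identity $A_\xi(I+\Theta)=(I+\Theta)\mathcal D_\xi$ gives the formula for $\mathcal D_\xi$ and \eqref{e:ric}. In particular $\mathcal D_\xi=N+O(\delta)$, and
\[
A\Theta-\Theta N=\Theta(\mathcal D_\xi-N)-(I-P)B_\xi(I+\Theta).
\]
Because $N^2=0$, the map $\Theta\mapsto A\Theta-\Theta N$ has the bounded inverse $Y\mapsto A^{-1}Y+A^{-2}YN$. Absorbing the first term on the right proves (ii).

For (iii) we use two symmetries. The antilinear map $\zeta\mapsto\overline{\zeta(-\cdot)}$ commutes with $A_\xi$, so the characteristic polynomial of $\mathcal D_\xi$ is real. Next, $A_\xi^*=L_\xi D$, and so $A_\xi^*D^{-1}=-D^{-1}A_\xi$. Thus $D^{-1}$ maps the generalized eigenspace of $A_\xi$ for $\lambda$ injectively into that of $A_\xi^*$ for $-\lambda$. It follows that the eigenvalues of $\mathcal D_\xi$, counted with multiplicity, are invariant under $\lambda\mapsto-\bar\lambda$. The trace is then both real and imaginary, hence zero.

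Finally, $\mathcal D_\xi^2=-(\det\mathcal D_\xi)I$. If $\det\mathcal D_\xi\ge0$, this gives $\|e^{t\mathcal D_\xi}\|\le1+|t|\,\|\mathcal D_\xi\|$, and (i) completes the proof.
\end{proof}

\section{Proofs of the Main Theorems}\label{s:proof}

\subsection{Proof of Theorem \ref{T:mod}}

Let $\xi=qn$. All estimates below are uniform in $n$. By \eqref{e:N}, Proposition \ref{p:reduce} applies with $N=N_n$ for small $q$, and it gives $\Theta=O(q)$. Since $N_n\Theta=0$, we also have $B_\xi\Theta=O(q^2)$. By Lemma \ref{l:kernel} and \eqref{e:M},
\[
M_\xi=\frac{|\hat\omega(\xi)|^2}\alpha\,n\otimes n+O(q^2)=\frac{\Gamma^2}\alpha\,n\otimes n+O(q^2).
\]
Consequently $\mathcal D_\xi=N_n+O(q^2)$.

One entry is needed to higher accuracy. By \eqref{e:PB} and the Hermitian symmetry of $K_\xi$,
\begin{equation}\label{e:entry}
\Gamma\,n\cdot\mathcal D_\xi m=\langle K_\xi*\partial_m\omega,\partial_m\omega\rangle+\langle\Theta m,K_\xi*\partial_m\omega\rangle .
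\end{equation}
The key point is that, on the transverse translation mode, derivatives in the Bloch parameter are derivatives in the shear. Since $(k+qn)\cdot m=k\cdot m$, the term $k=0$ drops out, and
\[
K_\xi*\partial_m\omega=\frac i\alpha\sum_{k\ne0}(k\cdot m)\left[\frac{\hat\omega(k+qn)e^{i(k+qn)\cdot x}}{|k+qn|^2}-\frac{\hat\omega(k)e^{ik\cdot x}}{|k|^2}\right].
\]
Comparison with \eqref{e:h} gives
\begin{equation}\label{e:key1}
K_\xi*\partial_m\omega=-iq\,h+O(q^2)\quad\text{in }C^1(\overline\core).
\end{equation}
Similarly,
\begin{equation}\label{e:key2}
\begin{aligned}
\langle K_\xi*\partial_m\omega,\partial_m\omega\rangle
&=\frac1\alpha\sum_{k\ne0}(k\cdot m)^2\left[\frac{|\hat\omega(k+qn)|^2}{|k+qn|^2}-\frac{|\hat\omega(k)|^2}{|k|^2}\right]\\
&=q^2\,\partial_s^2E(0,\omega)+O(q^3),
\end{aligned}
\end{equation}
where the terms linear in $q$ cancel under $k\mapsto-k$.

Now apply \eqref{e:ric} to the vector $m$. Since $\mathcal D_\xi m=O(q^2)$, \eqref{e:key1} gives
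\[
A\Theta m=iq\,gDh+O(q^2).
\]
Here we used that $gDh$ is even and so lies in $\X_\perp$. By \eqref{e:eta} and Lemma \ref{l:unmod},
\[
\Theta m=-iq\,\eta+O(q^2).
\]
Inserting this, \eqref{e:key1} and \eqref{e:key2} into \eqref{e:entry}, we obtain
\[
\Gamma\,n\cdot\mathcal D_\xi m=\alpha\mu(n)q^2+O(q^3).
\]
In the basis $(m,n)$ we therefore have
\[
\mathcal D_\xi=\begin{pmatrix}O(q^2)&-2\Omega+O(q^2)\\[1mm] \dfrac{\mu(n)}{2\Omega}q^2+O(q^3)&O(q^2)\end{pmatrix}.
\]
The matrix $S(q)=\operatorname{diag}(-iq,2\Omega)$ converts these coordinates into shear and mean velocity, and
\[
\frac1{iq}\,S(q)\,\mathcal D_\xi\,S(q)^{-1}=\mathcal W(n)+O(q).
\]
In particular $\det\mathcal D_\xi=\mu(n)q^2+O(q^3)$. The theorem now follows from Propositions \ref{p:reduce} and \ref{p:hex}. \qed

\subsection{Proof of Theorem \ref{T:disp}}

Let $\xi=\eps\beta$, and let $\mathcal K_\beta$ denote the kernel $K_\beta$ of the fixed lattice $\Lambda_0$. Then $K_\xi(x)=\mathcal K_\beta(\eps x)$. Lemma \ref{l:kernel} for $\Lambda_0$ gives, near $x=0$ and uniformly in $\beta$,
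\begin{equation}\label{e:der}
|\nabla^2\mathcal K_\beta|\le C,\qquad|\nabla^3\mathcal K_\beta|\le C|\beta|,\qquad|\nabla^4\re\mathcal K_\beta|\le C|\beta|^2 .
\end{equation}

Every $\zeta\in\X$ has zero integral. Hence, on $B_2$,
\[
|\nabla K_\xi*\zeta|\le C\eps^2\|\zeta\|,\qquad|\nabla^2K_\xi*\zeta|\le C\eps^3|\beta|\,\|\zeta\| .
\]
If $\zeta\in\X_\perp$, its first moments also vanish, and the first bound improves to $C\eps^3|\beta|\,\|\zeta\|$. By \eqref{e:trans}, $gD$ maps affine functions into $\ran P$. It follows that
\[
\|B_\xi\|\le C\eps^2,\qquad\|(I-P)B_\xi\|+\|B_\xi(I-P)\|\le C\eps^3|\beta| .
\]

By Propositions \ref{p:exist} and \ref{p:H}, the constant $C_0$ can be chosen independent of $\eps$, and $\|a\cdot\nabla\omega\|$ is uniformly equivalent to $|a|$. So for small $\eps$, Proposition \ref{p:reduce} applies with $N=0$ to all $\beta$ at once, and
\[
\|PB_\xi\Theta\|\le C\eps^6|\beta|^2 .
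\]
The function $\nabla^2\re\mathcal K_\beta$ is even in $x$. The last bound in \eqref{e:der} and \eqref{e:M} therefore give
\[
M_\xi=\eps^2\Gamma^2\big(\mathcal M(\beta)+O(\eps^2|\beta|^2)\big),\qquad\mathcal M(\beta):=-\nabla^2\mathcal K_\beta(0).
\]
The matrix $\mathcal M(\beta)$ is real and bounded. Since $\Omega=\eps^2\Gamma/2\pi$, we conclude that
\[
\det\mathcal D_\xi=\Omega^2\big(4\pi^2\det\mathcal M(\beta)+O(\eps^2|\beta|^2)\big).
\]
Lemma \ref{l:point} turns this into \eqref{e:disp}.

Finally, divide \eqref{e:disp} by $q^2=\eps^2|\beta|^2$, let $\beta\to0$, and use Theorem \ref{T:mod} and \eqref{e:small}. For the triangular lattice we get
\[
\mu=\frac{\Omega^2}{4\eps^2}\big(1+O(\eps^2)\big)=\frac{\Gamma\Omega}{8\pi}\big(1+O(\eps^2)\big).
\]
For the square lattice, with $n$ along an axis, we get $\mu(n)=\frac{\Omega^2}{4\eps^2}(1-5\gamma_4+O(\eps^2))$. This is negative for small $\eps$ by \eqref{e:gamma4}. \qed

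\subsection{Proof of Theorem \ref{T:main}}

By Lemma \ref{l:tri}, the triangular lattice satisfies $1-|b(\beta)|^2\ge|\beta|^2/160$. In view of \eqref{e:disp}, we can fix $\eps$ so small that $\det\mathcal D_\xi>0$ for every $\xi\in\BZ(\Lambda)\setminus\{0\}$. Then
\begin{equation}\label{e:group}
\|e^{tA_\xi}\|\le C(1+|t|)\quad\text{uniformly in }\xi .
\end{equation}
The same bound holds for $A_0:=A$, by \eqref{e:H} and Lemma \ref{l:unmod}.

From now on constants may depend on $u$ but not on $\Sigma$, and $\|\cdot\|_p$ is the norm of $L^p(\Sigma)$. We treat $t\geq0$; negative times are identical. Let $\mathcal B=-\nabla^\perp(-\Delta)^{-1}$ be the Biot--Savart operator on $\Sigma$. The operator $\mathcal B\dv$ has norm at most one on $L^2$.

Let $\ell^2\X$ be the $\ell^2$ sum of one copy of $\X$ for each core in $\Sigma$. An element $\zeta\in\ell^2\X$ has zero integral on each core. It is therefore the divergence of a field with $L^2$ norm at most $C\|\zeta\|_2$, and
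\[
\|\mathcal B\zeta\|_{H^1}\le C\|\zeta\|_{\ell^2\X}.
\]
Also, a divergence-free field $z\in L^2(\Sigma)$ has a stream function in each core. Hence $z\cdot\nabla\omega^{\rm per}\in\ell^2\X$, with norm at most $C\|z\|_2$.

\begin{lemma}\label{l:forced}
Let $T\ge1$, and let $z\in C([0,T];L^2(\Sigma))$ be divergence free. The solution $\zeta\in C([0,T];\ell^2\X)$ of
\[
\zeta_t+D\zeta+(\mathcal B\zeta+z)\cdot\nabla\omega^{\rm per}=0,\qquad\zeta(0)=0,
\]
satisfies $\sup_{[0,T]}\|\mathcal B\zeta\|_{H^1}\le CT^2\sup_{[0,T]}\|z\|_2$.
\end{lemma}

\begin{proof}
The Fourier transform in the lattice index is unitary on $\ell^2\X$. It turns the homogeneous equation into $\zeta_t=A_\xi\zeta$. On the plane $\xi$ ranges over $\BZ(\Lambda)$, and on a torus it ranges over a finite subset containing $0$. Now use \eqref{e:group} and Duhamel's formula.
\end{proof}

\emph{Proof of (i).} Let $\sigma=e^{-tD}\curl v_0$. Its $L^2$ norm is constant, and $\partial_t\mathcal B\sigma=-\mathcal B\dv(u\sigma)$. Thus
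\[
\|\mathcal B\sigma(t)\|_{H^1}\le C(1+t)\|v_0\|_{H^1}.
\]
The difference $\curl v-\sigma$ solves the equation of Lemma \ref{l:forced} with $z=\mathcal B\sigma$. This gives the cubic bound. The generator of a polynomially bounded group has imaginary spectrum.

\medskip
\emph{Proof of (ii).} We estimate the velocity by Duhamel's formula and the vorticity by transport, a device used for instability in \cite{BGS,L04b}. The solution $v\in C(\R;H^3)$ exists globally by the classical theory. Let $\sigma$ be $\curl v_0$ transported by $u+v$, and put $\zeta=\curl v-\sigma$. Then $\omega^{\rm per}+\zeta$ is transported by $u+v$, that is,
\begin{equation}\label{e:nl}
\zeta_t+(u+v)\cdot\nabla\zeta+v\cdot\nabla\omega^{\rm per}=0,\qquad\zeta(0)=0.
\end{equation}
In particular $\|\curl v\|_\infty\le C$.

Fix $T\ge1$ with $T^9\delta\le c$. Suppose that on some interval $[0,t_*]\subset[0,T]$ we have
\begin{equation}\label{e:boot}
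y:=\sup_{[0,t_*]}\|v\|_2\le2C_1T^3\delta .
\end{equation}
The constant $C_1\ge1$ is chosen below, and $c$ is then taken small. All estimates that follow hold on $[0,t_*]$.

First we show that $\zeta$ stays near the cores. The local div--curl estimate gives
\[
\|v\|_\infty\le C\big(r^{-1}\|v\|_2+r\|\curl v\|_\infty\big),\qquad0<r\le1,
\]
so $\|v\|_\infty\le Cy^{1/2}\le1$. Along a particle path $\psi$ changes at the rate $v\cdot\nabla\psi$. Its total change is thus at most $CTy^{1/2}\le C(C_1c)^{1/2}$. For small $c$, a particle starting in $\core$ cannot leave $\core'$. Hence $\zeta$ is supported in $\core'+\Lambda$.

Next, \eqref{e:nl} gives $\|\zeta(t)\|_p\le C\int_0^t\|v\|_p$ for $p=2,4$. Together with Ladyzhenskaya's inequality $\|v\|_4^2\le C\|v\|_2\|v\|_{H^1}$, this yields
\begin{equation}\label{e:H1}
\|v\|_{H^1}\le C(\delta+Ty),\qquad\|v\zeta\|_2\le CTy(\delta+Ty).
\end{equation}
Since $\|u+v\|_\infty\le C$, we also have $\|\mathcal B\sigma\|_2\le CT\delta$, as in (i).

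Now split $\zeta=\zeta_1+\zeta_2$, where
\[
\zeta_1(t)=-\int_0^te^{-(t-t')D}\dv(v\zeta)(t')\,dt' .
\]
For any vector field $Y$, we have $e^{-tD}\dv Y=\dv\big((\nabla\Phi_t\,Y)\circ\Phi_{-t}\big)$. The field $v\zeta$ is supported where \eqref{e:stretch} holds. Therefore
\[
\|\mathcal B\zeta_1\|_2\le CT^2\sup\|v\zeta\|_2\le CT^3y(\delta+Ty).
\]
The remainder satisfies $(\partial_t+D)\zeta_2=-v\cdot\nabla\omega^{\rm per}$ and $\zeta_2(0)=0$. So it lies in $\ell^2\X$ and solves the equation of Lemma \ref{l:forced} with $z=\mathcal B\sigma+\mathcal B\zeta_1$. We conclude that
\[
y\le C_1T^3\delta+CT^5(\delta+Ty)\,y,
\]
which defines $C_1$.

Under \eqref{e:boot}, the coefficient of $y$ on the right is at most $CC_1T^9\delta$, which is below $1/4$ for small $c$. Hence $y\le\frac43C_1T^3\delta$. By continuity, \eqref{e:boot} holds with $t_*=T$. Then \eqref{e:H1} gives $\|v\|_{H^1}\le CT^4\delta$ on $[0,T]$. Taking $T=1+t$ completes the proof. \qed

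\appendix
\section{Lattices of Point Vortices}\label{a:point}

The dispersion relation below and the stability of the triangular point-vortex lattice are due to Tkachenko \cite{T66}. We give proofs because we need a quantitative bound on the whole Brillouin zone. For the facts about elliptic functions, see \cite{We}.

Identify $\R^2$ with $\C$, and let $\Lambda_0$ have cell area $\pi$. Let $\sigma_W,\zeta_W,\wp$ be its Weierstrass functions, and put $\gamma_j=\sum_{l\neq0}l^{-j}$ for even $j\ge4$. Then
\begin{equation}\label{e:laurent}
\zeta_W(z)=\frac1z-\sum_{j\ge4}\gamma_jz^{j-1},\qquad\wp(z)=\frac1{z^2}+\sum_{j\ge4}(j-1)\gamma_jz^{j-2}
\end{equation}
for $|z|$ less than the shortest period. By Legendre's relation there is a unique $\gamma_2\in\C$ for which
\[
Z(z)=\zeta_W(z)-\gamma_2z-\bar z
\]
is $\Lambda_0$-periodic. We define
\begin{equation}\label{e:b}
b(\beta)=\gamma_2+\tfrac12\big(Z(\kappa)^2-\wp(\kappa)\big),\qquad\kappa=\frac{i\beta}2 .
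\end{equation}
The map $\beta\mapsto\kappa$ sends $\Lambda_0^*$ onto $\Lambda_0$, and it sends $\BZ(\Lambda_0)$ onto the Voronoi cell of $\Lambda_0$.

\begin{lemma}\label{l:point}
We have $4\pi^2\det\mathcal M(\beta)=1-|b(\beta)|^2$.
\end{lemma}

\begin{proof}
Let $G$ and $G_\beta$ be the Green functions of $\Lambda_0$. We claim that
\[
-4\pi\partial_zG=Z(z),\qquad-4\pi\partial_zG_\beta=\frac{\sigma_W(z+\kappa)}{\sigma_W(z)\sigma_W(\kappa)}\,e^{-(\gamma_2\kappa+\bar\kappa)z}.
\]
In the first identity, the difference of the two sides is entire, periodic and odd, so it vanishes. In the second, both sides are meromorphic with simple poles on $\Lambda_0$ and residue one at $0$. Under $z\mapsto z+l$ both are multiplied by $e^{\bar l\kappa-l\bar\kappa}=e^{i\beta\cdot l}$. Their difference is thus bounded and entire, and it vanishes because this character is nontrivial.

Expanding at $z=0$ gives
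\[
-4\pi\partial_z\mathcal K_\beta=Z(\kappa)+b\,z+\bar z+O(|z|^2).
\]
The Hessian of $\mathcal K_\beta$ at $0$ is real. Its determinant is therefore
\[
4\big((\partial_z\partial_{\bar z}\mathcal K_\beta)^2-|\partial_z^2\mathcal K_\beta|^2\big)=\frac{1-|b|^2}{4\pi^2}.\qedhere
\]
\end{proof}

For the square and triangular lattices, symmetry gives $\gamma_2=0$. Writing $\kappa=|\kappa|e^{i\theta}$, we then find from \eqref{e:laurent} that
\[
b=-\frac{\bar\kappa}{\kappa}+\frac12\big(\bar\kappa^2-5\gamma_4\kappa^2\big)+O(|\kappa|^4),
\]
and so
\begin{equation}\label{e:small}
1-|b(\beta)|^2=\tfrac14|\beta|^2\big(1-5\re(\gamma_4e^{4i\theta})\big)+O(|\beta|^4).
\end{equation}
The triangular lattice has $\gamma_4=0$. For the square lattice $\sqrt\pi\,\Z[i]$, the Fourier expansion of the Eisenstein series gives
\begin{equation}\label{e:gamma4}
5\gamma_4=\frac{\pi^2}9\Big(1+240\sum_{j\ge1}\frac{j^3}{e^{2\pi j}-1}\Big)>1 .
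\end{equation}

\begin{lemma}\label{l:tri}
For the triangular lattice, $|b(\beta)|\le1-|\beta|^2/160$ on $\BZ(\Lambda_0)\setminus\{0\}$.
\end{lemma}

\begin{proof}
Here $\Lambda_0=d\,\Z[e^{i\pi/3}]$ with $d^2=2\pi/\sqrt3$, and $\gamma_j=0$ unless $6$ divides $j$.

We first bound the coefficients. The $j$th hexagonal ring of $\Z[e^{i\pi/3}]$ has $6j$ points, all of modulus at least $\sqrt3j/2$. On the first ring $l^6=1$. On the second, six points have $l^6=-27$ and six have $l^6=64$. The remaining rings contribute at most
\[
\frac{128}9\sum_{j\ge3}j^{-5}<0.1
\]
to $\sum|l|^{-6}$. Hence
\[
d^6|\gamma_6|\le6-\tfrac6{27}+\tfrac6{64}+0.1<6,\qquad d^{6j}|\gamma_{6j}|\le6+\tfrac6{27}+\tfrac6{64}+0.1<6.5 .
\]

In the Voronoi cell we have $\rho:=|\kappa|^2\le d^2/3<1.21$ and $x:=\rho^3/d^6\le1/27$. Set
\[
U=\sum_{j\ge1}\gamma_{6j}\kappa^{6j},\qquad V=\sum_{j\ge1}(6j-1)\gamma_{6j}\kappa^{6j}.
\]
The bounds above give
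\[
|U|\le\Big(6+\frac{6.5}{26}\Big)x=6.25\,x,\qquad|V|\le\Big(30+6.5\sum_{j\ge1}\frac{6j+5}{27^j}\Big)x\le33\,x .
\]
By \eqref{e:laurent},
\[
2\kappa^2b=(1-\rho-U)^2-1-V=-\rho(2-\rho)+\big[U^2-2(1-\rho)U-V\big].
\]
Since $\rho|1-\rho|\le0.26$ and $d^6>47.7$, the modulus of the bracket is at most
\[
\big(12.5\,|1-\rho|+34.5\big)x\le\frac{12.5\cdot0.26+34.5\cdot1.21}{47.7}\,\rho^2<0.95\,\rho^2 .
\]
Thus $2\rho|b|\le2\rho-0.05\rho^2$, that is, $|b|\le1-\rho/40$. Since $\rho=|\beta|^2/4$, the lemma follows.
\end{proof}

\end{document}
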